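\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\vol}{\textnormal{vol}}
\newcommand{\sing}{\textnormal{sing}}
\newcommand{\Index}{\textnormal{index}}
\newcommand{\Ind}{\textnormal{Ind}}
\newcommand{\folding}{\mathfrak{f}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The Weyl Law and Equidistribution for Harmonic Maps]{The Weyl Law and Equidistribution for Harmonic Maps into Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

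\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension $n\geq 3$ admits infinitely many stationary harmonic maps into each round sphere $S^k$, $k\geq 3$, with energies obeying a Weyl law. The existence of one nonconstant such map is due to M.~Karpukhin and D.~Stern. The proof rests on a covering by stable balls, adapted from work of N.~S.~Aiex, S.~McCurdy and P.~Minter, which prevents solutions of controlled index from concentrating energy on sets of small volume. We also bound the singular sets of these maps, and find equidistributing harmonic maps for metrics arbitrarily close to a given one. The last argument also applies to minimal hypersurfaces: for generic metrics of positive Ricci curvature in dimensions $3$ to $7$, it removes the averaging from the equidistribution theorem of F.~C.~Marques, A.~Neves and A.~Song.
\end{abstract}

\maketitle

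\section{Introduction}

Our purpose here is to show that harmonic maps into spheres are as plentiful as minimal hypersurfaces. We construct infinitely many of them on any closed manifold of dimension at least three, and we determine the growth of their energies. These are the counterparts for harmonic maps of Yau's conjecture and of Gromov's Weyl law.

Throughout, $(M^n,g)$ is a closed connected smooth Riemannian manifold, $E(u)=\frac12\int_M|du|^2$, and $d_k:=\min\{k+1,6\}$; the remaining terminology is fixed in Section \ref{sec:prelim}. Our main result is the following:

\begin{thmx}\label{thm:A}
Let $n\geq 3$ and $k\geq 3$. There is a constant $a=a(n,k)\in(0,\infty)$ such that every $(M^n,g)$ admits stationary harmonic maps $u_p:M\to S^k$, $p=1,2,\dotsc$, obeying
$$\lim_{p\to\infty}p^{-2/n}E(u_p)=a\,\vol(M)^{1-2/n};$$
$$C_0^{-1}p-1\leq \Index(u_p)\leq p,$$
where $C_0=C_0(M,g,k)$. Each $u_p$ is smooth outside a closed set of Hausdorff dimension at most $n-d_k$, and is smooth everywhere if $n<d_k$.
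\end{thmx}

For example, every closed Riemannian $3$-manifold has infinitely many smooth harmonic maps into $S^3$ with distinct energies. The estimates behind Theorem \ref{thm:A} hold for all maps of finite index, and no energy bound needs to be assumed:

\begin{thmx}\label{thm:B}
Let $n\geq3$ and $k\geq 3$, and let $u:M\to S^k$ be a stationary harmonic map of finite index. Then
$$E(u)\leq C_0\left(1+\Index(u)\right)^{2/n}.$$
If $n>d_k$, then also, for every $r\in(0,1]$,
$$\vol\left(B_r(\sing(u))\right)\leq C_0\left(1+\Index(u)\right)^{d_k/n}r^{d_k};$$
here $C_0=C_0(M,g,k)$.
\end{thmx}

If the metric may be perturbed, the energy can be made to spread evenly over $M$:

\begin{thmx}\label{thm:C}
Let $n\geq 3$ and $k\geq 3$. There are metrics $g_p$ conformal to $g$, converging smoothly to $g$, and stationary harmonic maps $v_p:(M,g_p)\to S^k$ of index at most $p+o(p)$, such that
$$\tfrac12\,p^{-2/n}|dv_p|^2\,d\vol\rightharpoonup a\,\vol(M)^{-2/n}\,d\vol\qquad\text{as measures on }M.$$
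\end{thmx}

The proof of Theorem \ref{thm:C} also gives a result on minimal hypersurfaces:

\begin{thmx}\label{thm:D}
Let $3\leq n\leq 7$. For a $C^\infty$-generic metric on $M^n$ there is a sequence of varifolds $V_j$, each a finite sum with positive integer multiplicities of \emph{pairwise disjoint} closed embedded minimal hypersurfaces, such that $\|V_j\|/\|V_j\|(M)\rightharpoonup \vol/\vol(M)$.

In particular, a generic metric of positive Ricci curvature admits \emph{connected} closed embedded minimal hypersurfaces $\Sigma_j$ with
$$\lim_{j\to\infty}\frac{1}{\mathcal H^{n-1}(\Sigma_j)}\int_{\Sigma_j}f=\frac{1}{\vol(M)}\int_Mf\qquad\text{for all }f\in C(M).$$
\end{thmx}

The closest earlier result to Theorem \ref{thm:A} is due to M.~Karpukhin and D.~Stern (\cite{KS}). By min-max for the Ginzburg--Landau energy, they found on every $(M,g)$ one nonconstant stationary harmonic map into $S^k$, of index at most $k+1$. Infinite families were known in the presence of symmetry (\cite{BC}, \cite{CW}), and are classical when $b_1(M)>0$, since one may then map into a great circle. Eigenvalue optimisation (\cite{Vi}) gives a sequence of harmonic maps on any manifold, but the dimension of the target is not fixed along it. To our knowledge, the existence of infinitely many stationary harmonic maps from a general manifold into a given sphere was open.

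For minimal hypersurfaces, Yau's conjecture was settled in dimensions $3$ to $7$ through \cite{MN}, \cite{IMN} and \cite{So2}. The Weyl law is due to Y.~Liokumovich, F.~C.~Marques and A.~Neves (\cite{LMN}). See \cite{GG2} for the Allen--Cahn version, and \cite{CFS} for Yau's conjecture for nonlocal minimal surfaces. F.~C.~Marques, A.~Neves and A.~Song (\cite{MNS}) proved generic equidistribution for sums $\Sigma_1+\dots+\Sigma_j$ of hypersurfaces which may cross one another. Equidistribution of the individual min-max hypersurfaces was conjectured in \cite{MN}, and we know of no earlier construction, for generic metrics, of a sequence which equidistributes without averaging.

Our main tool comes from N.~S.~Aiex, S.~McCurdy and P.~Minter (\cite{AMM}), who build on A.~Song (\cite{So1}). They sort the points of a minimal hypersurface by the dyadic size of the stability radius, bound the number of stable balls needed at each scale by the index, and sum the local estimates over the scales. We carry this out for maps. Theorem \ref{thm:B} is the direct analogue of their result, with an exponent like that in \cite{So1}; its first inequality can also be derived from the eigenvalue bounds of \cite{GNY}.

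The covering has a second use, which is the heart of the Weyl law. In \cite{LMN}, sweepouts of the pieces of $M$ are glued at a cost bounded by the area of the interfaces. No such bound is available for maps. Instead, the covering shows that a solution of index at most $p+1$ can store only a small fraction of $p^{2/n}$ in a set of small volume, whatever weight is placed on the energy (Theorem \ref{nonconcentration}). We may therefore switch off the energy near the interfaces without changing the leading term of the min-max values. To pass from critical points to min-max values we use a nonlinear penalisation (Lemma \ref{penalisation}), in place of the linear variations of the metric in \cite{IMN} and \cite{MNS}. The same penalisation gives Theorems \ref{thm:C} and \ref{thm:D}.

We should point out the limits of these results. The target $S^2$ is excluded, because it admits stable bubbles. Theorem \ref{thm:C} does not assert equidistribution for $g$ itself. The hypersurfaces of Theorem \ref{thm:D} are not claimed to realise the widths, so the conjecture of \cite{MN} in its original form is not settled here.

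\section{Preliminaries}\label{sec:prelim}

After rescaling $g$, we assume that the injectivity radius is at least $4$. We always have $n\geq3$, and $k\geq 3$ until Section \ref{sec:minimal}. Unless otherwise indicated, $C$ depends only on $(M,g)$ and $k$. We write $B_r(A)$ for the open $r$-neighbourhood of a set $A$.

Fix a smooth radial function $W:\R^{k+1}\to[0,\infty)$ which equals $\frac14(1-|y|^2)^2$ for $|y|\leq 2$, equals $|y|^2$ for large $|y|$, and has positive radial derivative for $|y|>1$. For $\eps>0$, $u\in H^1(M;\R^{k+1})$ and $f\in C^\infty(M)$, set
$$e_\eps(u):=\tfrac12|du|^2+\eps^{-2}W(u),\qquad E^f_\eps(u):=\int_Mf\,e_\eps(u),\qquad E_\eps:=E_\eps^1.$$
A \emph{weight} is a smooth function $w>0$. We call it \emph{moderate} if $\|\log w\|_{C^3}\leq 1$. For any weight, $E^w_\eps$ is even, coercive and $C^2$, satisfies the Palais--Smale condition, and has Fredholm Hessians. Its critical points are smooth, obey $|u|\leq 1$ by the maximum principle, and solve
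\begin{equation}\label{E:GL}
-\Delta_wu=\lambda u,\qquad \lambda:=\eps^{-2}(1-|u|^2)\geq 0,\qquad \Delta_w:=w^{-1}\textnormal{div}(w\nabla\,\cdot\,).
\end{equation}
The second variation at such a point is
$$\Q_u(\xi)=\int_M\left(|d\xi|^2-\lambda|\xi|^2+2\eps^{-2}\langle u,\xi\rangle^2\right)w,\qquad \xi\in H^1(M;\R^{k+1}).$$

\textbf{Note:} Equation \eqref{E:GL} is the unweighted equation for $S^1$-invariant maps on the warped product $(M\times S^1,\,g+w^2d\vartheta^2)$. Local results for the unweighted equation therefore apply to it.

A map $u\in H^1(M;S^k)$ is a \emph{stationary harmonic map} if it solves $-\Delta u=|du|^2u$ weakly and is critical for $E$ under deformations of the domain. We write $\sing(u)$ for the complement of the largest open set on which $u$ is smooth. The second variation is
$$\Q_u(\xi)=\int_M|d\xi|^2-|du|^2|\xi|^2,\qquad \xi\in H^1\cap L^\infty,\quad \langle u,\xi\rangle=0.$$

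By a \emph{solution} we mean either a critical point of some $E^w_\eps$, or a stationary harmonic map. In the first case we put $e:=e_\eps(u)$. In the second we put $\eps:=0$, $w:=1$ and $e:=\frac12|du|^2$. The next definition transfers notions from \cite{So1} and \cite{AMM} to this setting.

\begin{definition}
Let $u$ be a solution. Its index, $\Index(u)$, is the supremum of the dimensions of the subspaces on which $\Q_u$ is negative definite. We call $u$ stable in an open set $\Omega$ if $\Q_u(\xi)\geq0$ whenever $\xi$ has compact support in $\Omega$. The folding number $\folding(u)$ is the supremum of the sizes of families of disjoint open sets in each of which $u$ is unstable. The stability radius is
$$s_u(x):=\sup\{r\in[0,1]: u\text{ is stable in }B_r(x)\}.$$
\end{definition}

Since test fields have compact support, $u$ is stable in $B_{s_u(x)}(x)$.

\begin{lemma}\label{folding}
Let $u$ be a solution of finite index. Then $\folding(u)\leq\Index(u)$ and $s_u>0$ everywhere. Moreover, for each $r\in(0,1]$, the set $\{s_u<r\}$ is covered by at most $\folding(u)$ balls of radius $2r$.
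\end{lemma}

\begin{proof}
Fields with disjoint supports are $\Q_u$-orthogonal, which gives the first claim.

If $u$ were unstable in every punctured ball about $x$, we could select infinitely many disjoint unstable annuli. So $u$ is stable in some $B_r(x)\setminus\{x\}$. As $n\geq 3$, a bounded $H^1$ field can be cut off near $x$ with arbitrarily small change in $\Q_u$. Hence $u$ is stable in $B_r(x)$.

Finally, choose a maximal disjoint family of balls $B_r(x_i)$ with $s_u(x_i)<r$. Each is unstable, so there are at most $\folding(u)$ of them. By maximality the doubled balls cover $\{s_u<r\}$.
\end{proof}

We also need the regularity scale, in the spirit of \cite{CN}.

\begin{definition}
The regularity scale of a solution $u$ is
$$\rho_u(x):=\sup\left(\{0\}\cup\{r\in(0,1]: e\leq r^{-2}\text{ a.e. in }B_r(x)\}\right).$$
\end{definition}

The function $\rho_u$ is $1$-Lipschitz, and $e\leq\rho_u^{-2}$ almost everywhere. For a harmonic map, $\sing(u)=\{\rho_u=0\}$. The small energy regularity theorem (\cite{CS} for $\eps>0$; \cite{Ev}, \cite{Be} for $\eps=0$) takes the following form:

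\begin{theorem}\label{small energy}
There is $\eta=\eta(M,g,k)\in(0,1)$ such that the following holds. If $u$ is a solution with moderate weight, $R\in(0,1]$, and $\int_{B_R(x)}e\leq\eta R^{n-2}$, then $\rho_u(x)\geq\eta R$.
\end{theorem}

\subsection{Stable solutions}
We first recall the partial regularity of stable maps.

\begin{theorem}[\cite{LW}; see also \cite{HW}, \cite{KS}]\label{lin wang}
Let $u$ be a locally stable stationary harmonic map from a Riemannian $n$-manifold into $S^k$, $k\geq3$. Then $\sing(u)$ has Hausdorff dimension at most $n-d_k$, and is empty if $n<d_k$.
\end{theorem}

Stability yields a Hardy inequality for the energy density. The test fields are the usual conformal ones (\cite{SU}), and a version for $\eps>0$ appears in \cite{KS}. What matters to us is that the constant does not depend on the weight.

\begin{lemma}\label{hardy}
If a solution $u$ is stable in $\Omega$, then for every Lipschitz function $\psi$ with compact support in $\Omega$,
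$$\int e\,\psi^2w\leq 10\int|d\psi|^2w.$$
\end{lemma}

\begin{proof}
Let $\Pi:=\textnormal{Id}-u\otimes u$, and let $S\geq0$ be the sum of $\Q_u(\psi\xi)$ over the columns $\xi$ of $\Pi$. If $\eps=0$, then $|\Pi|^2=k$ and $|d\Pi|^2=2|du|^2$. Thus $S=\int k|d\psi|^2-(k-2)|du|^2\psi^2$, and the claim follows.

Now let $\eps>0$, and take all integrals with respect to $w\,d\vol$. Put $m:=|u|^2$ and $b:=\langle u,du\rangle$. Then $k\leq|\Pi|^2\leq k+1$, and \eqref{E:GL} gives
$$\langle-\Delta_w\Pi,\Pi\rangle=2|du|^2-2|b|^2-2\lambda m(1-m),\qquad 2\eps^{-2}|\Pi u|^2=2\lambda m(1-m).$$
Integrating by parts,
$$S=\int|\Pi|^2|d\psi|^2+\left(2|du|^2-2|b|^2-\lambda|\Pi|^2\right)\psi^2.$$
Testing \eqref{E:GL} with $\psi^2u$ gives
\begin{equation}\label{E:test}
\int|du|^2\psi^2=\int\lambda m\psi^2-2\psi\langle b,d\psi\rangle.
\end{equation}
Insert this in $S$ and use $-4\psi\langle b,d\psi\rangle-2|b|^2\psi^2\leq2|d\psi|^2$. We obtain $(k-2)\int\lambda\psi^2\leq(k+3)\int|d\psi|^2$, and so $\int\lambda\psi^2\leq6\int|d\psi|^2$. Since $|b|\leq|du|$, \eqref{E:test} now gives $\int|du|^2\psi^2\leq16\int|d\psi|^2$. To finish, note that $e\leq\frac12|du|^2+\frac14\lambda$.
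\end{proof}

Like the classical Hardy inequalities, this one improves itself when tested with a small negative power of a distance-like function. The result is a quantitative form of the capacity argument of \cite{HW} and \cite{LW}.

\begin{lemma}\label{higher}
There is $q_0=q_0(M,g,k)\in(2,3)$ such that the following holds. If a solution $u$ with moderate weight is stable in $B_s(y)$, $s\leq1$, then
$$\int_{B_{s/2}(y)}\rho_u^{-q_0}\leq Cs^{n-q_0}.$$
\end{lemma}

\begin{proof}
Let $\gamma\in(0,\frac12)$, $q:=2+2\gamma$ and $\tau\in(0,1)$. The constants below are independent of $\tau$, and also of $\gamma$ until it is fixed. Set
$$\rho:=\max\{\rho_u,\tau\},\qquad\zeta:=\left(\tfrac34s-\dist(\cdot,y)\right)_+,\qquad h:=\zeta/\rho.$$
The function $\psi:=\zeta h^\gamma$ obeys $|d\psi|\leq2h^\gamma+\gamma h^{1+\gamma}$. Lemma \ref{hardy} gives
\begin{equation}\label{E:H}
H:=\int e\,\zeta^q\rho^{-2\gamma}\leq C\gamma^2\int h^q+C\int h^{2\gamma}.
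\end{equation}

Suppose that $h(x)\geq8/\eta$. Let $r$ be the power of $2$ with $r/2<\rho(x)\leq r$, and put $R:=2r/\eta\leq\zeta(x)/2$. As $\rho_u(x)<\eta R$, Theorem \ref{small energy} gives $\int_{B_R(x)}e>\eta R^{n-2}$. On $B_R(x)$ we have $\zeta\geq\zeta(x)/2$ and $\rho\leq2R$. Therefore
$$h(x)^q\leq CR^{-n-2\gamma}\int_{B_R(x)\cap\{\rho\leq2R\}}e\,\zeta^q.$$
Integrate this over the points $x$ with a given $R$, apply Fubini's theorem, and sum over the dyadic values of $R$. Since $\sum_{R\geq\rho/2}R^{-2\gamma}\leq C\gamma^{-1}\rho^{-2\gamma}$, we get from \eqref{E:H} that
$$\int h^q\leq Cs^n+C\gamma^{-1}H\leq Cs^n+C\gamma\int h^q+C\gamma^{-1}\int h^{2\gamma}.$$
Fix $\gamma$ with $C\gamma\leq\frac14$, and absorb the last term by Young's inequality. This gives $\int h^q\leq Cs^n$. Now let $\tau\downarrow0$.
\end{proof}

\section{Energy and Singular Set Estimates}\label{sec:estimates}

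In this section we pass from stable solutions to solutions of finite index, and prove Theorem \ref{thm:B}. Everything follows from the next lemma. It is the dyadic covering of \cite{AMM}, localised to a set of given volume.

\begin{lemma}\label{covering}
Let $u$ be a solution of finite index, $A\subset M$, $r_0\in(0,1]$, and $v:=\vol(B_{r_0}(A))$. There is a countable family of balls $B_{s_i}(y_i)$, with $s_i\leq r_0$, such that $u$ is stable in each of them, the balls $B_{s_i/2}(y_i)$ cover $A$, and
$$\sum_is_i^{n-q}\leq C_q\left(v^{1-q/n}\folding(u)^{q/n}+r_0^{-q}\right)\qquad\text{for all }q\in(0,n);$$
here $C_q=C_q(M,g,q)$.
\end{lemma}

\begin{proof}
For $j\geq0$, put $r_j:=2^{-j}r_0$ and
$$A_j:=\{x\in A: r_j\leq\min\{s_u(x),r_0\}<2r_j\}.$$
By Lemma \ref{folding}, these sets cover $A$. Let $Y_j$ be a maximal $r_j/2$-separated subset of $A_j$, and take the balls $B_{r_j}(y)$ with $y\in Y_j$. They are stable, and the concentric balls of half the radius cover $A$.

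The balls $B_{r_j/4}(y)$, $y\in Y_j$, are disjoint and lie in $B_{r_0}(A)$, so $|Y_j|\leq Cvr_j^{-n}$. For $j\geq1$ we have $A_j\subset\{s_u<2r_j\}$, which lies in $\folding(u)$ balls of radius $4r_j$. So in this case we also have $|Y_j|\leq C\folding(u)$. Hence
$$\sum_is_i^{n-q}\leq Cr_0^{-q}+C\sum_{j\geq1}\min\left\{vr_j^{-q},\ \folding(u)r_j^{n-q}\right\}.$$
If $\folding(u)>0$, split the last sum at $r_j=(v/\folding(u))^{1/n}$. Both parts are geometric series, and the claim follows.
\end{proof}

Our first application is the non-concentration estimate needed for the Weyl law. The weight need not be moderate, and it affects only the choice of $r_0$.

\begin{theorem}\label{nonconcentration}
There is $C_1=C_1(M,g)$ such that the following holds. Let $r_0\in(0,1]$, and let $u$ be a solution of finite index whose weight obeys $|d\log w|\leq1/r_0$. Then for every closed set $A\subset M$,
$$\int_Ae\leq C_1\vol(B_{r_0}(A))^{1-2/n}\,\Index(u)^{2/n}+C_1r_0^{-2}.$$
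\end{theorem}

\begin{proof}
On each ball from Lemma \ref{covering}, the oscillation of $\log w$ is at most $2$. So Lemma \ref{hardy}, with a standard cut-off, gives $\int_{B_{s_i/2}(y_i)}e\leq Cs_i^{n-2}$. Now sum over $i$, taking $q=2$.
\end{proof}

The second application is compactness. For $w=1$ this is due to \cite{KS}. We include a proof by covering, since we need varying weights.

\begin{theorem}\label{compactness}
Let $\eps_j\downarrow0$, let $w_j\to w$ be a smoothly convergent sequence of moderate weights, and let $u_j$ be critical points of $E^{w_j}_{\eps_j}$ with $\Index(u_j)\leq I$. Then, along a subsequence, $u_j\to u$ in $H^1$ and $e_{\eps_j}(u_j)\to\frac12|du|^2$ in $L^1$. The limit $u:M\to S^k$ is a stationary harmonic map for the metric $w^{2/(n-2)}g$, and has index at most $I$.
\end{theorem}

\begin{proof}
Lemmas \ref{higher} and \ref{covering} give $\int_M\rho_{u_j}^{-q_0}\leq C(1+I)^{q_0/n}$. In particular the functions $e_{\eps_j}(u_j)$ are bounded in $L^{q_0/2}$, and so are uniformly integrable. Pass to a subsequence along which $u_j\rightharpoonup u$ in $H^1$ and $\rho_{u_j}\to\rho_\infty$ uniformly. Then $|u|=1$, and $\rho_\infty>0$ almost everywhere by Fatou's lemma.

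Near a point $x$ with $\rho_\infty(x)>0$ there is a ball $B_r(x)$ on which $e_{\eps_j}(u_j)\leq\Lambda$, for some $\Lambda$ and all large $j$. On this ball $|u_j|\to1$ uniformly. Since $\frac12\eps_j^2\Delta_{w_j}\lambda_j=|u_j|^2\lambda_j-|du_j|^2$, we have
$$-\eps_j^2\Delta_{w_j}\lambda_j+\lambda_j\leq4\Lambda,\qquad\lambda_j\leq\eps_j^{-2}.$$
As in \cite{BBH}, compare $\lambda_j$ with $4\Lambda+\eps_j^{-2}\exp\left(c(\dist(\cdot,x)^2-r^2)/\eps_j\right)$ for small $c>0$. This bounds $\lambda_j$ uniformly on $B_{r/2}(x)$. By \eqref{E:GL}, $u_j\to u$ in $C^1$ near $x$, and $\eps_j^{-2}W(u_j)=\frac14\eps_j^2\lambda_j^2\to0$ there. Vitali's theorem now gives both convergence statements.

The identities $\textnormal{div}(w_j(u_j^\alpha\nabla u_j^\beta-u_j^\beta\nabla u_j^\alpha))=0$ pass to the limit. So does the vanishing of the first variation under deformations of the domain. Since $\frac12\int w|du|^2$ is the energy for $w^{2/(n-2)}g$, the map $u$ is stationary harmonic for this metric.

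Finally, let $\xi\in H^1\cap L^\infty$ be orthogonal to $u$, and set
$$\xi_j:=|u_j|^2\xi-\langle u_j,\xi\rangle u_j,\qquad\phi_j:=|u_j|^2|\xi|^2-\langle u_j,\xi\rangle^2.$$
Then $\langle\xi_j,u_j\rangle=0$ and $\xi_j\to\xi$ in $H^1$. Also $|\xi_j|^2=|u_j|^2\phi_j$, and $\phi_j$ is bounded in $H^1\cap L^\infty$. Test \eqref{E:GL} with $\phi_ju_j$. As $d|u_j|^2\to0$ in $L^2$, we find
$$\int\lambda_j|\xi_j|^2w_j=\int\left(|du_j|^2\phi_j+\tfrac12\langle d|u_j|^2,d\phi_j\rangle\right)w_j\to\int|du|^2|\xi|^2w.$$
Thus $\Q_{u_j}(\xi_j)$ converges to the second variation of $u$ at $\xi$. The maps $\xi\mapsto\xi_j$ are linear, so the index of $u$ is at most $I$.
\end{proof}

For the singular set we use quantitative stratification, as in \cite{AMM}. Say that $u$ is \emph{$(j,\delta)$-symmetric} on $B_t(x)$ if, in normal coordinates rescaled to the unit ball, it is within $\delta$ in $L^2$ of a $0$-homogeneous map which is invariant along a $j$-dimensional subspace.

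\begin{theorem}[\cite{NV}]\label{naber valtorta}
Let $0<r<t\leq1$, and let $u:B_{2t}(y)\to S^k$ be a stationary harmonic map with $\int_{B_{2t}(y)}e\leq\Lambda t^{n-2}$. Consider the points $x\in B_t(y)$ such that $u$ is not $(j+1,\delta)$-symmetric on $B_{t'}(x)$ for any $t'\in[r,t)$. They form a set of volume at most $C(M,g,k,\Lambda,\delta)\,t^jr^{n-j}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The energy bound is Theorem \ref{nonconcentration} with $A=M$ and $r_0=1$. Now let $n>d_k$. We claim that there is $\delta=\delta(M,g,k)\in(0,1)$ with the following property: if $t\leq\delta$, and $u$ is stable in $B_{2t}(x)$ and $(n-d_k+1,\delta)$-symmetric on $B_t(x)$, then $\rho_u(x)>\delta t$.

If not, take counterexamples with $\delta\to0$ and rescale them to $t=1$. Lemma \ref{higher} is scale invariant, so the argument of Theorem \ref{compactness} applies on the unit ball. A subsequence converges there in $H^1$ to a stable stationary harmonic map for the Euclidean metric. The limit is $0$-homogeneous and invariant along a subspace of dimension $n-d_k+1$. If it were nonconstant it would be singular along this subspace, contrary to Theorem \ref{lin wang}. So it is constant, and the rescaled energies tend to zero. Theorem \ref{small energy} then gives $\rho_u(x)\geq\eta t$ for late terms of the sequence, a contradiction.

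Next suppose that $u$ is stable in $B_s(y)$, $s\leq1$, and put $t:=\delta s/8$. We claim that
\begin{equation}\label{E:local}
\vol\left(\{\rho_u\leq r\}\cap B_{s/2}(y)\right)\leq Cs^{n-d_k}r^{d_k}\qquad\text{for all }r>0.
\end{equation}
This is trivial if $r\geq\delta t$. Otherwise, cover $B_{s/2}(y)$ by boundedly many balls of radius $t$ centred in it. By Lemma \ref{hardy}, the energy on each doubled ball is at most $Ct^{n-2}$. At a point where $\rho_u\leq r$, the first claim rules out $(n-d_k+1,\delta)$-symmetry at every scale in $[r/\delta,t)$. So Theorem \ref{naber valtorta} gives \eqref{E:local}.

Sum \eqref{E:local} over the balls from Lemma \ref{covering}, with $A=M$, $r_0=1$ and $q=d_k$. As $B_r(\sing(u))\subset\{\rho_u\leq r\}$, the result follows.
\end{proof}

\section{The Weyl Law}\label{sec:weyl}

In this section we prove Theorem \ref{thm:A}. Let $\Omega$ be $M$, or a compact Lipschitz domain in $M$ or in $\R^n$, and write $E_\eps(u;\Omega):=\int_\Omega e_\eps(u)$.

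For a compact set $X=-X$ in $H^1(\Omega;\R^{k+1})\setminus\{0\}$, let $\Ind(X)$ be its $\mathbb Z_2$-cohomological index (\cite{FR}). We use three properties: it does not decrease under odd continuous maps; it is subadditive over finite covers by compact symmetric sets; and $\Ind(S^p)=p+1$. The next definition follows \cite{GG1}.

\begin{definition}
Let $\F_p(\Omega)$ be the family of such sets $X$ with $\Ind(X)\geq p+1$. For an even functional $G$, put $c_p(G):=\inf_{X\in\F_p(\Omega)}\max_XG$. The widths of $\Omega$ are
$$\omega_p^\eps(\Omega):=c_p(E_\eps(\,\cdot\,;\Omega)),\qquad\omega_p(\Omega):=\lim_{\eps\downarrow0}\omega_p^\eps(\Omega)=\sup_{\eps>0}\omega^\eps_p(\Omega).$$
\end{definition}

The widths are nondecreasing in $p$. Dilating $\Omega$ by $\ell$ multiplies $\omega_p$ by $\ell^{n-2}$, and a $(1+\delta)$-bi-Lipschitz map changes it by a factor of at most $(1+\delta)^{n+2}$. Small spheres about the origin show that $\omega_p^\eps(\Omega)\leq E_\eps(0;\Omega)$.

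We use the following min-max principle.

\begin{theorem}[{\cite[Chapter 10]{Gh}}; see also {\cite[Section 3]{GG1}}]\label{minmax}
Let $G$ be an even $C^2$ functional on $H^1(M;\R^{k+1})$ which is bounded below, satisfies the Palais--Smale condition, and has Fredholm Hessians at its critical points. If $c_p(G)<G(0)$, then $G$ has a critical point at level $c_p(G)$ with Morse index at most $p$.
\end{theorem}

Next comes the Lusternik--Schnirelmann inequality, as in \cite{Gr}, \cite{LMN} and \cite{GG2}.

\begin{lemma}\label{LS}
Let $\Omega_1,\dotsc,\Omega_N\subset\Omega$ be Lipschitz domains with disjoint interiors, and let $p\geq p_1+\dots+p_N$. Then every $X\in\F_p(\Omega)$ contains a map $u$ with $E_\eps(u;\Omega_i)\geq\omega^\eps_{p_i}(\Omega_i)$ for all $i$. In particular, $\omega_p(\Omega)\geq\sum_i\omega_{p_i}(\Omega_i)$.
\end{lemma}

\begin{proof}
If not, then by compactness there is $\delta>0$ such that the sets
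$$X_i:=\{u\in X:E_\eps(u;\Omega_i)\leq\omega^\eps_{p_i}(\Omega_i)-\delta\}$$
cover $X$. Restriction to $\Omega_i$ is odd and continuous. It maps $X_i$ onto a set which omits $0$ and does not belong to $\F_{p_i}(\Omega_i)$. So $\Ind(X_i)\leq p_i$, and hence $\Ind(X)\leq p$, a contradiction.
\end{proof}

We now construct sweepouts of the cube $K:=[0,1]^n$. The use of polynomials together with a grid goes back to \cite{Gr} and \cite{Gut}, and the distance to the complex roots was used in \cite{GG1}. Here we order the dyadic cubes along an interval, and we combine three rotated grids so that the maps degenerate only in codimension three.

\begin{lemma}\label{sweepout}
We have $\omega_p(K)\leq C(n)p^{2/n}$ for all $p\geq1$.
\end{lemma}

\begin{proof}
Attach a closed interval $I_Q$ to each dyadic cube $Q\subset K$ as follows. Set $I_K:=[0,1]$, and match the children of $Q$ with the $2^n$ equal subintervals of $I_Q$. Let $P$ be a nonzero real polynomial of degree at most $p$, with set of complex roots $Z(P)$. Define
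$$\alpha_Q(P):=\pm\min\left\{1,\ \dist(I_Q,Z(P))/|I_Q|\right\},$$
where the sign is that of $P$ on $I_Q$. This is odd in $P$, and is continuous by Hurwitz's theorem. Writing $\delta_Q:=\dist(\cdot,\R^n\setminus Q)$, set
$$f_P:=\sup_Q\,\alpha_Q(P)_+\delta_Q-\sup_Q\,\alpha_Q(P)_-\delta_Q.$$
Then $f_P$ is $2$-Lipschitz, and $P\mapsto f_P$ is odd and continuous in the uniform norm. The cubes containing a given point in their interior are nested, and so are their intervals. Thus at each point one of the two suprema vanishes, and $|f_P|=\sup_Q|\alpha_Q(P)|\delta_Q$.

Call $Q$ \emph{good} if $|\alpha_Q(P)|=1$. Each root spoils at most three cubes of each generation. So the family $\mathcal G$ of maximal good cubes covers $K$ up to a null set, and it has at most $\min\{2^{jn},3\cdot2^np\}$ members of side $2^{-j}$. Writing $\ell_Q$ for the side of $Q$, the same summation as in Lemma \ref{covering} gives
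\begin{equation}\label{E:cubes}
\sum_{Q\in\mathcal G}\ell_Q^{n-2}\leq C\sum_{j\geq0}\min\{2^{jn},p\}\,2^{-j(n-2)}\leq Cp^{2/n}.
\end{equation}

Let $D:=[-1,2]^n$. Fix similarities $T_1,T_2,T_3$ mapping $D$ into $K$, such that any three rows of their linear parts, one taken from each, are linearly independent. As $n\geq3$, generic rotations achieve this. Put
$$F_P:=(f_P\circ T_1,\ f_P\circ T_2,\ f_P\circ T_3):D\to\R^3\subset\R^{k+1}.$$
Up to a null set, $D$ is partitioned into cells $D\cap\bigcap_iT_i^{-1}(Q_i)$ with $Q_1,Q_2,Q_3\in\mathcal G$. Such a cell has diameter at most $C\ell$, where $\ell:=\min_i\ell_{Q_i}$.

On this cell, $|F_P|^2\geq\sum_i(\delta_{Q_i}\circ T_i)^2$, and each $\delta_{Q_i}$ is the least of $2n$ affine functions. So $|F_P|^{-2}$ is bounded by a sum of $(2n)^3$ terms $|\Lambda|^{-2}$. Here each $\Lambda:\R^n\to\R^3$ is an affine surjection whose linear part belongs to a fixed finite list. Since $|y|^{-2}$ is locally integrable on $\R^3$, the cell contributes at most $C\ell^{n-2}$ to $\int_D|F_P|^{-2}$.

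Once the smallest of the three cubes is given, there are boundedly many choices for the other two. Indeed, the candidates have disjoint interiors, have side at least $\ell$, and meet a set of diameter at most $C\ell$. So \eqref{E:cubes} gives $\int_D|F_P|^{-2}\leq Cp^{2/n}$.

The maps $u_P:=F_P/\max\{|F_P|,\eps\}$ obey $e_\eps(u_P)\leq C|F_P|^{-2}$, and for fixed $\eps$ they are uniformly Lipschitz. Mollify them at a sufficiently small scale, and let $P$ range over a unit sphere of polynomials. This gives an odd continuous map $S^p\to H^1(K;\R^{k+1})$ along which $E_\eps\leq Cp^{2/n}$. For small $\eps$ its image omits $0$, because $E_\eps(0;K)\to\infty$. The image then belongs to $\F_p(K)$.
\end{proof}

\begin{corollary}\label{cube}
The limit $a:=\lim_{p\to\infty}p^{-2/n}\omega_p(K)$ exists and lies in $(0,\infty)$.
\end{corollary}

\begin{proof}
Divide $K$ into $m^n$ equal cubes. Lemma \ref{LS} gives $\omega_{m^np}(K)\geq m^2\omega_p(K)$. Together with monotonicity in $p$, this shows that the limit exists and equals $\sup_pp^{-2/n}\omega_p(K)$. It is finite by Lemma \ref{sweepout}.

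A set in $\F_{k+1}(K)$ admits no odd map to $S^k$, so it contains a map $u$ with mean zero. As $1\leq C(|y|^2+W(y))$, the Poincar\'e inequality gives $1\leq CE_\eps(u;K)$ for $\eps\leq1$. Thus $a>0$.
\end{proof}

To compare $M$ with a cube we use the following decomposition.

\begin{lemma}\label{decomposition}
Let $\Omega\subset M$ be a Lipschitz domain or $M$ itself, and let $\delta\in(0,1)$. There are $\ell>0$ and disjoint compact sets $K_1,\dotsc,K_N\subset\Omega$, each $(1+\delta)$-bi-Lipschitz to $[0,\ell]^n$, with $\vol(\Omega\setminus\bigcup_iK_i)\leq\delta$.

Moreover, there are a Euclidean cube $K'$ of volume at most $(1+\delta)N\ell^n$ and a Lipschitz map $\Phi:M\to K'$ such that:
\begin{enumerate}
\item[\textnormal{(a)}] $\Phi$ sends the $K_i$ onto disjoint cubes by $(1+\delta)$-bi-Lipschitz maps;
\item[\textnormal{(b)}] $\Phi$ is bi-Lipschitz on each simplex of some triangulation of $M$.
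\end{enumerate}
\end{lemma}

\begin{proof}
Take a triangulation carrying a piecewise flat metric which is $(1+\delta)$-bi-Lipschitz to $g$. For small $\ell$ we can choose disjoint flat cubes $K_i$ of side $\ell$, inside the open simplices, which fill all but $\delta$ of the volume of $\Omega$. As $N\to\infty$ when $\ell\to0$, disjoint isometric copies of them fit into a cube $K'$ of the stated volume. This defines $\Phi$ on $\bigcup_iK_i$.

Subdivide so that each $K_i$ is a subcomplex and each simplex meets $\bigcup_iK_i$ in at most one of its faces. Send the remaining vertices to points of $K'$ in general position, and extend affinely.
\end{proof}

The next lemma turns information about critical points of bounded index into information about widths.

\begin{lemma}[Penalisation]\label{penalisation}
Let $w$ be a weight, let $f_1,\dotsc,f_N\in C^\infty(M)$, and let $\theta:\R^N\to[0,\infty)$ be smooth with bounded gradient. Suppose that the functions
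$$w_{t,z}:=w+t\sum_i\partial_i\theta(z)f_i,\qquad t\in[0,1],\quad z\in\R^N,$$
have a common positive lower bound. Set
$$\Psi:=(E_\eps^{f_1},\dotsc,E_\eps^{f_N}),\qquad G_t:=E^w_\eps+t\,\theta\circ\Psi.$$
If $c_p(G_0)<c_p(G_1)<G_0(0)$, then there are $t\in[0,1]$ and $u$ such that, with $z:=\Psi(u)$:
\begin{enumerate}
\item[\textnormal{(a)}] $\theta(z)>0$;
\item[\textnormal{(b)}] $u$ is a critical point of $E_\eps^{w_{t,z}}$ of index at most $p+N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differential of $G_t$ at $u$ equals that of $E_\eps^{w_{t,z}}$, where $z=\Psi(u)$. The two Hessians differ by a form of finite rank, which vanishes on the kernel of $d\Psi(u)$. A Palais--Smale sequence for $G_t$ is bounded, and $\nabla\theta\circ\Psi$ converges along a subsequence. That subsequence is Palais--Smale for a fixed weight, and so it subconverges. Thus Theorem \ref{minmax} applies to each $G_t$.

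The critical values of $G_0$ form a null set. Indeed, its critical points form a compact subset of $C^{2,1/2}$, and on this space the functional is smooth. Near each of them, the Lyapunov--Schmidt reduction identifies the critical values with those of a smooth function of finitely many variables, to which Sard's theorem applies.

Since $0\leq\theta\circ\Psi\leq C'(1+G_0)$ for some $C'$, the function $t\mapsto c_p(G_t)$ is continuous and nondecreasing. It is not constant, so for some $t$ the number $c_p(G_t)$ is not a critical value of $G_0$. Let $u$ be a critical point of $G_t$ at this level with index at most $p$. Then (b) holds, because $\ker d\Psi(u)$ has codimension at most $N$.

If $\theta(z)=0$, then $\nabla\theta(z)=0$, as $\theta\geq0$. In that case $u$ would be a critical point of $G_0$ at the level $c_p(G_t)$, contrary to the choice of $t$. This proves (a).
\end{proof}

\begin{theorem}[Weyl Law]\label{weyl}
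If $\Omega\subset M$ is a Lipschitz domain or $M$ itself, then
$$\liminf_{p\to\infty}p^{-2/n}\omega_p(\Omega)\geq a\,\vol(\Omega)^{1-2/n}.$$
Moreover, every $\omega_p(M)$ is finite, and
$$\lim_{p\to\infty}p^{-2/n}\omega_p(M)=a\,\vol(M)^{1-2/n}.$$
\end{theorem}

\begin{proof}
Fix $\delta\in(0,1)$ and apply Lemma \ref{decomposition}. By Lemma \ref{LS},
$$\omega_p(\Omega)\geq(1+\delta)^{-n-2}N\ell^{n-2}\omega_{\lfloor p/N\rfloor}(K).$$
So the lower limit is at least $(1+\delta)^{-n-2}a(N\ell^n)^{1-2/n}$. Letting $\delta\to0$ gives the first claim.

Now take $\Omega=M$. By property (b) of $\Phi$, there is a constant $C_\Phi$ such that $E_\eps(v\circ\Phi)\leq C_\Phi E_\eps(v;K')$ for all $v$ and $\eps$. The pull-back $v\mapsto v\circ\Phi$ is linear and continuous on $H^1$. For small $\eps$ it sends no map with $E_\eps(v;K')\leq\omega_p(K')+1$ to $0$, since $E_\eps(0)\to\infty$. It therefore sends almost optimal members of $\F_p(K')$ to members of $\F_p(M)$. In particular $\omega_p(M)<\infty$.

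Choose a weight $w\leq1$ with $w\leq\delta/C_\Phi$ outside $\bigcup_iK_i$, and with $w=1$ outside a closed set $A$ of volume at most $2\delta$. By property (a) of $\Phi$, we have $E^w_\eps(v\circ\Phi)\leq(1+C\delta)E_\eps(v;K')$. Hence, for small $\eps$,
\begin{equation}\label{E:weighted}
c_p(E_\eps^w)\leq(1+C\delta)\,\omega_p(K')\leq(1+C\delta)\vol(M)^{1-2/n}\omega_p(K).
\end{equation}

It remains to remove the weight. Choose $r_0\in(0,1]$, independent of $p$ and $\eps$, such that
$$\vol(B_{r_0}(A))\leq3\delta,\qquad|d\log(w+\tau(1-w))|\leq1/r_0\quad\text{for all }\tau\in[0,1].$$
Put
$$b:=C_1(3\delta)^{1-2/n}(p+1)^{2/n}+C_1r_0^{-2}.$$
Let $\theta:\R\to[0,\infty)$ be smooth, with $\theta=0$ on $(-\infty,b]$, $0\leq\theta'\leq1$, and $\theta(z)\geq z-b-1$. Form the functionals $G_t$ of Lemma \ref{penalisation} from the single function $f_1:=1-w$. Then
$$G_0=E^w_\eps,\qquad G_1\leq E_\eps\leq G_1+b+1.$$
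In particular $c_p(G_1)\leq\omega_p(M)<G_0(0)$ for small $\eps$.

Each weight $w_{t,z}$ has the form $w+\tau(1-w)$ with $\tau\in[0,1]$. By Theorem \ref{nonconcentration}, a critical point of index at most $p+1$ for such a weight obeys $\Psi(u)\leq\int_Ae\leq b$, and so $\theta(\Psi(u))=0$. The conclusion of Lemma \ref{penalisation} is thus impossible, and we deduce that $c_p(G_1)=c_p(G_0)$. Consequently
$$\omega_p^\eps(M)\leq c_p(E_\eps^w)+b+1.$$
Combine this with \eqref{E:weighted}, let $\eps\to0$, and then let $p\to\infty$. We get
$$\limsup_{p\to\infty}p^{-2/n}\omega_p(M)\leq(1+C\delta)\,a\,\vol(M)^{1-2/n}+C_1(3\delta)^{1-2/n}.$$
Neither $C$ nor $C_1$ depends on $\delta$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $p$. For small $\eps$ we have $\omega_p^\eps(M)\leq\omega_p(M)<E_\eps(0)$. So Theorem \ref{minmax} gives a critical point of $E_\eps$ with energy $\omega_p^\eps(M)$ and index at most $p$. By Theorem \ref{compactness}, these subconverge as $\eps\to0$ to a stationary harmonic map $u_p$ with $E(u_p)=\omega_p(M)$ and $\Index(u_p)\leq p$.

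The asymptotics of the energy are given by Theorem \ref{weyl}. The lower bound on the index then follows from Theorem \ref{thm:B}. The regularity follows from Lemma \ref{folding} and Theorem \ref{lin wang}.
\end{proof}

\section{Equidistribution}\label{sec:equi}

In this section we prove Theorem \ref{thm:C}. Let $\mu:=\vol/\vol(M)$ and $L:=a\,\vol(M)^{1-2/n}p^{2/n}$. We use the Weyl law only in the following form. Given $\sigma>0$ and a small closed geodesic ball $\Omega\subset M$, if $p$ is large, and $\eps$ is then small, we have
\begin{equation}\label{E:W}
\omega^\eps_{\lfloor\mu(\Omega)p\rfloor}(\Omega)\geq(1-\sigma)\mu(\Omega)L,\qquad\omega_p^\eps(M)\leq(1+\sigma)L,\qquad E_\eps(0)>3L.
\end{equation}

The idea is that every nearly optimal sweepout passes through a nearly equidistributed map of nearly maximal energy. A low bump, placed over the equidistributed maps, therefore raises the width. This forces a critical point to lie under the bump.

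\begin{theorem}\label{equi}
Let $f_1,\dotsc,f_N:M\to[0,1]$ be smooth, with $f_1\equiv1$. There is $C_N=C_N(N)$ such that the following holds for all sufficiently small $\kappa>0$. If $p$ is large, and $\eps$ is then small, there are a weight $w=1+\sum_i\beta_if_i$ with $|\beta_i|\leq C_N\kappa$, and a critical point $u$ of $E_\eps^w$ of index at most $p+N$, such that
$$\left|L^{-1}E_\eps^{f_i}(u)-\int f_i\,d\mu\right|\leq3\kappa\qquad\text{for }i=1,\dotsc,N.$$
\end{theorem}

\begin{proof}
Put $m_i:=\int f_i\,d\mu$. Fix a smooth function $\chi:\R^N\to[0,1]$ which equals $1$ on $[-2,2]^N$ and vanishes outside $[-3,3]^N$, and define
$$\theta(z):=\kappa^2L\,\chi\left(\frac{L^{-1}z-m}{\kappa}\right).$$
Then $|\nabla\theta|\leq C_N\kappa$. So for small $\kappa$ we may form the functionals $G_t$ of Lemma \ref{penalisation}, with base weight $1$.

Choose finitely many disjoint small closed balls $\Omega_l$ such that
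$$\sum_l\mu(\Omega_l)\min_{\Omega_l}f\geq\int f\,d\mu-\frac{\kappa^2}{8}\qquad\text{for all }f\in\{f_i,\,1-f_i:1\leq i\leq N\}.$$
Take $p$ and $\eps$ such that \eqref{E:W} holds for these balls with $\sigma=\kappa^2/8$. Let $X\in\F_p(M)$. By Lemma \ref{LS}, there is $v\in X$ with
$$E^{f_i}_\eps(v)\geq\left(m_i-\tfrac14\kappa^2\right)L,\qquad E_\eps^{1-f_i}(v)\geq\left(1-m_i-\tfrac14\kappa^2\right)L\qquad\text{for all }i.$$

If $E_\eps(v)\leq(1+\kappa)L$, these inequalities give $|L^{-1}E_\eps^{f_i}(v)-m_i|\leq2\kappa$ for all $i$. Then $\theta(\Psi(v))=\kappa^2L$, and so $G_1(v)\geq(1+\frac34\kappa^2)L$. If instead $E_\eps(v)>(1+\kappa)L$, the same lower bound is immediate. As $X$ was arbitrary,
$$c_p(G_0)\leq\left(1+\tfrac18\kappa^2\right)L<\left(1+\tfrac34\kappa^2\right)L\leq c_p(G_1)\leq c_p(G_0)+\kappa^2L<G_0(0).$$
Lemma \ref{penalisation} now provides $w$ and $u$. The required inequalities hold because $\theta(\Psi(u))>0$.
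\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f_1\equiv1,f_2,\dotsc$ be smooth functions $M\to[0,1]$ whose span is dense in $C(M)$. For each $N$, choose $\kappa_N\leq1/N$ so small that Theorem \ref{equi} applies, and that its weights are moderate and obey $\|w-1\|_{C^N}\leq1/N$. Let $p_N\geq N^2$ be an increasing sequence of corresponding thresholds for $p$.

For $p_N\leq p<p_{N+1}$, apply Theorem \ref{equi} and let $\eps\to0$ along a sequence for which the coefficients $\beta_i$ converge. Theorem \ref{compactness} gives a metric $g_p=w^{2/(n-2)}g$ and a stationary harmonic map $v_p$ for it, of index at most $p+N$, with
$$\left|\frac{1}{2L}\int f_i|dv_p|^2-\int f_i\,d\mu\right|\leq\frac3N\qquad\text{for }i\leq N.$$
These maps have the stated properties.
\end{proof}

\section{Generalization to Minimal Hypersurfaces: Theorem \ref{thm:D}}\label{sec:minimal}

We now take $k=0$, so that $\eps E_\eps$ is the Allen--Cahn energy. Theorem \ref{minmax} and Lemmas \ref{LS} and \ref{penalisation} hold unchanged. In place of Theorem \ref{weyl} we use the Weyl law of P.~Gaspar and M.~A.~M.~Guaraco:

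\begin{theorem}[\cite{GG2}]
Let $k=0$. There is $a_0=a_0(n)>0$ such that the following holds for every compact Riemannian $n$-manifold $\Omega$, possibly with piecewise smooth boundary. Both $\liminf_{\eps\downarrow0}\eps\,\omega_p^\eps(\Omega)$ and $\limsup_{\eps\downarrow0}\eps\,\omega_p^\eps(\Omega)$ are asymptotic to $a_0\vol(\Omega)^{1-1/n}p^{1/n}$ as $p\to\infty$.
\end{theorem}

Thus \eqref{E:W} holds with $L:=\eps^{-1}a_0\vol(M)^{1-1/n}p^{1/n}$, and so does Theorem \ref{equi}.

To replace Theorem \ref{compactness} we recall three results. The first two concern solutions of the Allen--Cahn equation with $|u_j|\leq1$, bounded energy and $\eps_j\to0$. They are local, and we use them in their standard extension to smoothly convergent metrics (compare \cite{Gua}, \cite{GG2}).
\begin{enumerate}
\item[(1)] Along a subsequence, the energy measures converge to $c_0\|V\|$, where $V$ is a stationary integral varifold of codimension one and $c_0>0$ is universal (\cite{HT}).
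\item[(2)] In an open set where the solutions are stable, the regular part of $V$ is stable, and its singular set has codimension at least $7$ in $V$ (\cite{TW}).
\item[(3)] Suppose that a stationary integral $m$-varifold of codimension one has stable regular part and $\mathcal H^{m-1}$-null singular set. Then its singular set is empty for $m\leq6$ and discrete for $m=7$ (\cite{Wi}).
\end{enumerate}
The following is the weighted form of an argument from \cite{Gua}.

\begin{lemma}\label{interface}
Let $3\leq n\leq7$ and $k=0$. Let $\eps_j\downarrow0$, and let $w_j$ be weights converging smoothly to a weight $w$. Suppose that $u_j$ are critical points of $E_{\eps_j}^{w_j}$ with index at most $I$, and that $\eps_jE_{\eps_j}(u_j)$ is bounded. Then, along a subsequence,
$$\eps_je_{\eps_j}(u_j)\,d\vol\rightharpoonup c_0\sum_im_i\,\mathcal H^{n-1}|_{\Sigma_i}.$$
Here the $m_i$ are positive integers, and the $\Sigma_i$ are finitely many disjoint closed embedded hypersurfaces which are minimal for $w^{2/(n-1)}g$.
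\end{lemma}

\begin{proof}
Lift $u_j$ to an $S^1$-invariant solution on $(M\times S^1,\,g+w_j^2d\vartheta^2)$. If $u_j$ is stable in $\Omega$, then its lift is stable in $\Omega\times S^1$, as one sees by applying stability on each slice. By (1), a subsequence has an $S^1$-invariant stationary integral $n$-varifold $V$ as its limit.

Fix $x\in M$. There is $r>0$ such that, for each $r'\in(0,r)$, infinitely many $u_j$ are stable in $B_r(x)\setminus\overline B_{r'}(x)$. For otherwise there would be $I+1$ disjoint annuli about $x$, each unstable for all large $j$.

By (2), the regular part of $V$ is stable in $(B_r(x)\setminus\{x\})\times S^1$, and the singular set there is $\mathcal H^{n-1}$-null. As $n\geq3$, the circle $\{x\}\times S^1$ is $\mathcal H^{n-1}$-null and has zero capacity in $V$. So (3) applies in $B_r(x)\times S^1$, and the singular set is discrete. Being $S^1$-invariant, it is empty.

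Thus $V$ is a finite sum, with multiplicities, of disjoint minimal hypersurfaces $\Sigma_i\times S^1$. Each $\Sigma_i$ is critical for $\int_\Sigma w\,d\mathcal H^{n-1}$, which is the area in the metric $w^{2/(n-1)}g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\mathbf d$ metrise weak convergence of probability measures on $M$. For $\delta>0$, let $\mathcal O_\delta$ be the set of smooth metrics which admit a nonzero varifold $V=\sum_im_i\Sigma_i$, with the $\Sigma_i$ disjoint, closed, embedded, minimal and \emph{nondegenerate}, such that
$$\mathbf d\left(\frac{\|V\|}{\|V\|(M)},\ \frac{\vol}{\vol(M)}\right)<\delta.$$
Nondegenerate minimal hypersurfaces persist under small changes of the metric (\cite{Wh}), so $\mathcal O_\delta$ is open.

To see that it is dense, fix any metric $g$. Choose $f_1\equiv1,f_2,\dotsc,f_N$ such that every probability measure whose integrals against the $f_i$ are close enough to those of $\mu$ lies within $\delta/2$ of $\mu$. Apply Theorem \ref{equi} with $\kappa$ small and $p$ large and fixed. Then let $\eps\to0$ and use Lemma \ref{interface}.

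We obtain a metric $g'$, as close to $g$ as we like, and a varifold $V$ with all the required properties for $g'$ except perhaps nondegeneracy. By \cite[Proposition 2.3]{IMN}, a further arbitrarily small change of metric keeps the support of $V$ minimal and makes it nondegenerate. So $\mathcal O_\delta$ is dense.

Every metric in the residual set $\bigcap_j\mathcal O_{1/j}$ has the first property in the theorem. If such a metric has positive Ricci curvature, then any two closed minimal hypersurfaces meet (\cite{Fr}). Each $V_j$ is then a multiple of a single connected hypersurface, and the multiplicity cancels on normalising.
\end{proof}

\begin{thebibliography}{MNS19}

\bibitem[AMM22]{AMM} N.~S.~Aiex, S.~McCurdy and P.~Minter, \emph{Quantitative estimates on the singular set of minimal hypersurfaces with bounded index}, arXiv preprint (2022).

\bibitem[Bet93]{Be} F.~Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. \textbf{78} (1993).

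\bibitem[BBH93]{BBH} F.~Bethuel, H.~Brezis and F.~H\'elein, \emph{Asymptotics for the minimization of a Ginzburg--Landau functional}, Calc. Var. Partial Differential Equations \textbf{1} (1993).

\bibitem[BC97]{BC} P.~Bizo\'n and T.~Chmaj, \emph{Harmonic maps between spheres}, Proc. Roy. Soc. London Ser. A \textbf{453} (1997).

\bibitem[CFS23]{CFS} M.~Caselli, E.~Florit-Simon and J.~Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv preprint (2023).

\bibitem[CN13]{CN} J.~Cheeger and A.~Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013).

\bibitem[CS89]{CS} Y.~Chen and M.~Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. \textbf{201} (1989).

\bibitem[CW01]{CW} K.~Corlette and R.~M.~Wald, \emph{Morse theory and infinite families of harmonic maps between spheres}, Comm. Math. Phys. \textbf{215} (2001).

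\bibitem[Eva91]{Ev} L.~C.~Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. \textbf{116} (1991).

\bibitem[FR77]{FR} E.~R.~Fadell and P.~H.~Rabinowitz, \emph{Bifurcation for odd potential operators and an alternative topological index}, J. Funct. Anal. \textbf{26} (1977).

\bibitem[Fra66]{Fr} T.~Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. \textbf{83} (1966).

\bibitem[GG18]{GG1} P.~Gaspar and M.~A.~M.~Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

\bibitem[GG19]{GG2} P.~Gaspar and M.~A.~M.~Guaraco, \emph{The Weyl law for the phase transition spectrum and density of limit interfaces}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem[Gho93]{Gh} N.~Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge Tracts in Mathematics \textbf{107} (1993).

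\bibitem[GNY04]{GNY} A.~Grigor'yan, Y.~Netrusov and S.-T.~Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry \textbf{IX} (2004).

\bibitem[Gro88]{Gr} M.~Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. \textbf{1317} (1988).

\bibitem[Gua18]{Gua} M.~A.~M.~Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018).

\bibitem[Gut09]{Gut} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem[HW99]{HW} M.-C.~Hong and C.~Wang, \emph{On the singular set of stable-stationary harmonic maps}, Calc. Var. Partial Differential Equations \textbf{9} (1999).

\bibitem[HT00]{HT} J.~E.~Hutchinson and Y.~Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000).

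\bibitem[IMN18]{IMN} K.~Irie, F.~C.~Marques and A.~Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem[KS24]{KS} M.~Karpukhin and D.~Stern, \emph{Existence of harmonic maps and eigenvalue optimization in higher dimensions}, Invent. Math. \textbf{236} (2024).

\bibitem[LW06]{LW} F.-H.~Lin and C.~Wang, \emph{Stable stationary harmonic maps to spheres}, Acta Math. Sin. (Engl. Ser.) \textbf{22} (2006).

\bibitem[LMN18]{LMN} Y.~Liokumovich, F.~C.~Marques and A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018).

\bibitem[MN17]{MN} F.~C.~Marques and A.~Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017).

\bibitem[MNS19]{MNS} F.~C.~Marques, A.~Neves and A.~Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019).

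\bibitem[NV17]{NV} A.~Naber and D.~Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. \textbf{185} (2017).

\bibitem[SU84]{SU} R.~Schoen and K.~Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. \textbf{78} (1984).

\bibitem[Son23a]{So2} A.~Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023).

\bibitem[Son23b]{So1} A.~Song, \emph{Morse index, Betti numbers and singular set of bounded area minimal hypersurfaces}, Duke Math. J. \textbf{172} (2023); arXiv:1911.09166.

\bibitem[TW12]{TW} Y.~Tonegawa and N.~Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. \textbf{668} (2012).

\bibitem[Vin25]{Vi} D.~Vinokurov, \emph{Maximizing higher eigenvalues in dimensions three and higher}, arXiv preprint (2025).

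\bibitem[Whi91]{Wh} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\bibitem[Wic14]{Wi} N.~Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. \textbf{179} (2014).

\end{thebibliography}

\end{document}
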